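\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\kk}{\Bbbk}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}

\title{The codimension needed to realize a manifold as a leaf}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study which manifolds are leaves of foliations of closed manifolds in codimension greater than one. For every $q$, we construct a simply connected open manifold that is not homeomorphic to a leaf of any topological foliation of codimension at most $q$. In particular, the realization problem in codimension two has a negative answer.

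In the other direction, we let the leaves of a suspension read the itineraries of a horseshoe. This produces a smooth foliation of codimension $8n+11$ in which every connected $n$-manifold is a leaf, inside a compact set of zero entropy.
\end{abstract}

\maketitle

\section{Introduction}

A non-compact leaf in a closed manifold has to accumulate somewhere, and one expects this to restrict its topology. The problem of deciding which manifolds are leaves goes back to Sondow~\cite{So}. Much is known in codimension one. Cantwell and Conlon~\cite{CC} realize every open surface. Ghys~\cite{Gh} and Inaba, Nishimori, Takamura and Tsuchiya~\cite{INTT} give the first non-leaves. Further ones are due to Attie and Hurder~\cite{AH}, to Souza and Schweitzer~\cite{SS}, and to Meni\~no Cot\'on and Schweitzer~\cite{MS}, whose examples include some exotic $\R^4$'s.

In higher codimension, the known obstructions concern the metric of the leaf. Attie and Hurder~\cite{AH} use the entropy of Ghys, Langevin and Walczak~\cite{GLW} to obtain Riemannian manifolds that are not quasi-isometric to a leaf of any $C^1$ foliation (see also Zeghib~\cite{Ze}). For compact laminations, \'Alvarez L\'opez and Barral Lij\'o~\cite{AB} show that bounded geometry is the only restriction. Schweitzer~\cite{Sc} records as open the following problem: is every open manifold of dimension greater than two diffeomorphic to a leaf in codimension two, or in some higher codimension? To our knowledge, the literature contains no topological non-leaf in any codimension $q\geq2$.

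We answer both parts of this question. Let $q(n)$ be the least $q$ such that every connected $n$-manifold is diffeomorphic to a leaf of a smooth foliation of codimension $q$ of a closed manifold.

\begin{thm}\label{main}
There is a constant $c>0$ such that, for every $n\geq2$,
\[c\,(n/\log n)^{1/4}\leq q(n)\leq 8n+11.\]
\end{thm}

The lower bound requires no regularity of the foliation. It follows from the next statement, which is the central result of the article.

\begin{thm}[Section~\ref{secnon} below]\label{nonleaf}
There is a constant $C$ with the following property. For every $q\geq1$ and every $n\geq Cq^4\log(q+1)$, there is a simply connected open smooth $n$-manifold that is not homeomorphic to a leaf of any $C^0$ foliation of codimension at most $q$ of a closed topological manifold.
\end{thm}

The upper bound is achieved by a single foliation.

\begin{thm}[Section~\ref{secreal} below]\label{univ}
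For every $n\geq1$, there are a smooth foliation of codimension $8n+11$ of a closed manifold and a compact saturated set $K$ of zero geometric entropy, such that every connected $n$-manifold is diffeomorphic to an embedded leaf without holonomy contained in $K$.
\end{thm}

\begin{cor}
For every $q$, some leaf of a smooth foliation of a closed manifold is not homeomorphic to a leaf in codimension at most $q$.
\end{cor}

We do not determine the order of growth of $q(n)$. Our non-leaves have large dimension, and Theorem~\ref{nonleaf} says nothing about $3$- or $4$-manifolds.

The proof of Theorem~\ref{univ} uses suspensions, whose entropy is studied by Bacher~\cite{Ba}. Using the canonical parametrizations of the leaves, he identifies the time spent along a leaf with the weighted length of a holonomy word. When the holonomy is generated by one map $f$, the leaf through $t$ sees up to time $R$ the points $f^k(t)$ with $|k|$ at most a constant times $R$, and the entropy is read off this two-sided orbit segment~\cite[Theorem~1.4]{Ba}. Similarly, our leaves read orbit segments. We take for $f$ a horseshoe, and choose the itinerary of $t$ in order to prescribe what the leaf sees. A ball of radius $R$ then has access to $O(R)$ symbols only, so the manifold must be stretched before it can be described. The stretching is organized as in Kolmogorov's superposition theorem~\cite{Ko} and uses $4n+5$ copies of the suspension. Bacher's comparison also gives the bound on the entropy.

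Theorem~\ref{nonleaf} shows that no construction can work with a bounded number of transverse dimensions. Its proof is cohomological and independent of the above. A relatively compact piece $N$ of a simply connected leaf gives an open subset $N\times\R^q$ of the ambient manifold $M$, and the Stiefel--Whitney classes of $N$ come from $M$. Two characteristic classes $X,X'$ of the same degree define a pencil of symmetric forms $\int(X+\lambda X')yy'$. If $q=0$, a fixed $M$ can accommodate only finitely many simple eigenvalues $\lambda$. If $q>0$, products of compactly supported classes on $N\times\R^q$ vanish, but the square survives as a Steenrod operation, $q$ steps below the top one. We show that each pencil, taken at a generic eigenvalue, kills one more of the top operations. So $q+1$ independent pencils give a contradiction. The closest earlier results that we know are those of Kawauchi~\cite{Ka} and Ding, Wang and Yao~\cite{DWY}, on the impossibility of embedding all closed $n$-manifolds in one closed $(n+1)$-manifold.

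Section~\ref{secfol} collects what we need on foliations, suspensions and entropy. In Section~\ref{seceuc}, we describe all $n$-manifolds with finitely many tiles. Section~\ref{secreal} proves Theorem~\ref{univ}. Section~\ref{secnon} proves Theorem~\ref{nonleaf}, and uses only Lemma~\ref{reeb} from the preceding sections.

\subsection*{Notations}
Manifolds are second countable. Unless otherwise stated, they have no boundary, and manifolds and foliations are of class $C^\infty$. Closed manifolds need not be connected. We fix a smooth function $\chi\colon\R\to[0,1]$ with support in $(-1,1)$ and $\sum_{k\in\Z}\chi(\cdot-k)=1$, so that $\chi(0)=1$. We write $\kk$ for an algebraic closure of $\F_2$. The letter $C$ stands for constants whose value may vary.

\section{Foliations, suspensions and entropy}\label{secfol}

\subsection{Two facts about foliations}

The first one is Reeb's product lemma. For topological foliations, it follows from the work of Siebenmann~\cite[\S6]{Si}.

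\begin{lem}\label{reeb}
Let $L$ be a simply connected leaf of a $C^0$ foliation of codimension $q$ of a topological manifold $M$, and let $N$ be a relatively compact open subset of $L$. Then $N\times\R^q$ is homeomorphic to an open subset of $M$.
\end{lem}

The second one is the $h$-principle, which we quote in the form given in~\cite[\S1.1]{Me}.

\begin{thm}[Thurston~\cite{Th}]\label{thurston}
Let $M$ be a compact manifold with boundary, and let $\gamma$ be a Haefliger structure of codimension $q\geq2$ on $M$ with normal bundle $\nu$. Suppose that some surjective bundle map $TM\to\nu$ agrees near $\partial M$ with the differential of $\gamma$. Then $M$ has a foliation of codimension $q$ that agrees with $\gamma$ near $\partial M$.
\end{thm}

It allows us to work in open manifolds.

\begin{prop}\label{closing}
Let $U$ be a manifold with a foliation of codimension $q\geq1$, and let $K\subset U$ be compact. Foliate $U\times S^1$ by the products of a leaf with a point. Then, for some neighbourhood $\Delta$ of $K$, the foliation of $\Delta\times S^1$ extends to a foliation of codimension $q+1$ of a closed manifold containing $\Delta\times S^1$.
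\end{prop}

\begin{proof}
Let $\Delta$ be a compact neighbourhood of $K$ with smooth boundary. Choose a proper function $\varrho\colon U\to[-1,\infty)$, equal to $-1$ near $\Delta$, with $0$ as a regular value. Then $D=\{(x,r):\varrho(x)+r^2=0\}$ is a compact hypersurface of $U\times\R$. Let $M=D\times S^1$ and let $\pi\colon M\to U\times S^1$ be the projection. It is a local diffeomorphism near $\Delta'=\Delta\times\{1\}\times S^1$.

Choose a vector field transverse to $D$ and equal to $\partial_r$ near $\Delta\times\{1\}$. Send the generator of $TS^1$ to this field, and then identify $\partial_r$ with that generator. This gives an isomorphism $TM\to\pi^*T(U\times S^1)$ equal to $d\pi$ near $\Delta'$. Compose it with the projection to the normal bundle, and apply Theorem~\ref{thurston} to the pull-back of the foliation by $\pi$, on the complement of the interior of $\Delta'$.
\end{proof}

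\subsection{Suspensions}\label{subsusp}

Let $f$ be a diffeomorphism of $T=S^2$. Its suspension is the closed $3$-manifold $Y=(\R\times T)/\Z$, where $[z+1,t]=[z,f(t)]$. It has a projection $\mathrm{pr}\colon Y\to\R/\Z$, and its leaves have the canonical parametrizations $\phi_t(z)=[z,t]$.

Let $\mathscr C$ be a family of smooth curves from $\R$ to a finite-dimensional vector space $E$. The $k$-th \emph{letter} of $\gamma\in\mathscr C$ is the restriction of $\gamma(k+\cdot)$ to $[-1,1]$. Suppose that all the letters belong to a finite set $\mathscr A$. Choose $f$ with a horseshoe $\Lambda$, on which it is conjugate to the shift on $\mathscr A^{\Z}$. Let $t(\gamma)\in\Lambda$ be the point whose itinerary is the sequence of letters of $\gamma$.

\begin{lem}\label{reading}
There is a smooth map $B\colon Y\to E$ such that $B\circ\phi_{t(\gamma)}=\gamma$ for every $\gamma\in\mathscr C$.
\end{lem}

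\begin{proof}
For $a\in\mathscr A$, let $\beta_a$ be a smooth function on $T$, equal to $1$ at the points of $\Lambda$ with zeroth letter $a$ and to $0$ on the rest of $\Lambda$. Take
\[B([z,t])=\sum_{k\in\Z}\sum_{a\in\mathscr A}\beta_a(f^k(t))\,\chi(z-k)\,a(z-k).\qedhere\]
\end{proof}

\subsection{Entropy}

Let $K$ be a compact saturated set of a foliation, covered by finitely many flow boxes. Two points of $K$ on the same transversal are \emph{$(R,\eps)$-separated} if some word of length at most $R$ in the transition maps is defined at both, and sends them to points at distance at least $\eps$. Let $N(R,\eps)$ be the largest number of pairwise separated points. The geometric entropy is
\[h(K)=\sup_{\eps>0}\limsup_{R\to\infty}\frac1R\log N(R,\eps).\]
Its vanishing does not depend on the choices made~\cite{GLW}.

Say that the family $\mathscr C$ is \emph{sparse} if, among $R$ consecutive letters of a curve of $\mathscr C$, only $o(R)$ differ from the preceding one, uniformly in the curve and in the position. Let $\Lambda_0$ be the closure of the union of the orbits of the points $t(\gamma)$, and let $Y_0\subset Y$ be its suspension. The next argument is the comparison of~\cite[\S5.3]{Ba}, with several factors.

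\begin{lem}\label{entropy}
Let $U\subset Y^l$ be a submanifold transverse to the product foliation, with the induced foliation. If $\mathscr C$ is sparse, every compact saturated set $K$ of $U$ contained in $Y_0^l$ has zero entropy.
\end{lem}

\begin{proof}
Small flow boxes of $U$ have transverse coordinates in $T^l$, with transition maps $(f^{k_1},\dots,f^{k_l})$, $|k_i|\leq1$. A word of length at most $R$ has the same form with $|k_i|\leq R$. So there is $c=c(\eps)$ such that two points are not separated when their $l$ itineraries agree on $[-R-c,R+c]$. If $w(R)$ is the number of words of length $R$ in $\Lambda_0$, this gives $N(R,\eps)\leq Cw(2R+2c+1)^l$. By sparseness, $w(R)\leq\sum_{j\leq o(R)}\binom Rj|\mathscr A|^{j+1}=e^{o(R)}$.
\end{proof}

\section{Some Euclidean geometry}\label{seceuc}

In this section and the next, $n\geq1$ is fixed and $m=2n+2$. Constants depend only on $n$. For a submanifold $W\subset\R^m$ and $p\in W$, we write $P_p$ for the orthogonal projection to the normal space at $p$.

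\subsection{Almost flat embeddings}

\begin{lem}\label{flat}
For every $\delta>0$, every $n$-manifold $W$ has a proper embedding in $\R^m$ such that
\begin{equation}\label{reach}|P_p(p'-p)|\leq\delta|p'-p|^2,\qquad p,p'\in W.\end{equation}
\end{lem}

\begin{proof}
Embed $W$ properly in $\R^{2n+1}$. There is a continuous function $\kappa\geq1$ on $W$ such that $\dist(p'-p,T_pW)\leq\kappa(p)|p'-p|^2$ for all $p,p'\in W$. Let $\beta\colon W\to(0,1)$ be a continuous function, which we take small enough for the estimates below. A locally finite sum of small bump functions gives a smooth $u>0$ on $\R^{2n+1}$ such that $u$, $|Du|$ and $|D^2u|$ are at most $\beta(p)$ on the unit ball around each $p\in W$. Put $\ell=u^{-2}$ and $\Phi(x)=\ell(x)(x,1)\in\R^m$. Then $\Phi|_W$ is a proper embedding.

Let $p,p'\in W$ and $\Delta=|\Phi(p')-\Phi(p)|$. The estimate is trivial if $\Delta\geq1/\delta$, so suppose $\Delta<1/\delta$. We have $\ell(p')|p'-p|\leq(1+|p|)\Delta$ and $\ell(p')\geq\ell(p)-\Delta\geq\ell(p)/2$. Hence
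\[|p'-p|\leq2(1+|p|)\Delta/\ell(p)\leq u(p)/2.\]
On the segment $[p,p']$, it follows that $\ell\leq4\ell(p)$. Moreover $\ell$, $|D\ell|$ and $|D^2\ell|$ are at most $8\beta(p)^2\ell^2$ there. So $D\Phi$ and $D^2\Phi$ are bounded on this segment by $C(1+|p|)\beta(p)^2\ell(p)^2$. Taylor's formula gives
\[\dist\big(\Phi(p')-\Phi(p),D\Phi_p(T_pW)\big)\leq C\kappa(p)(1+|p|)^3\beta(p)^2\Delta^2\leq\delta\Delta^2.\qedhere\]
\end{proof}

By Federer~\cite[Theorems~4.18 and~4.8]{Fe}, inequality~\eqref{reach} implies that $W$ has a tubular neighbourhood of radius $1/(2\delta)$, and that the nearest point projection is $2$-Lipschitz on the tube of half this radius. It also bounds the second fundamental form by $2\delta$. Projecting the segment $[p,p']$ to $W$, we get
\begin{equation}\label{slow}\|P_p-P_{p'}\|\leq C\delta|p-p'|\qquad\text{if }|p-p'|\leq1/(4\delta).\end{equation}

\subsection{Tiles}

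Let $\mathscr T$ be a set of smooth maps defined on $[0,1]^m$. A smooth map $F$ on $\R^m$ is \emph{tiled by $\mathscr T$} if $F(g+\cdot)|_{[0,1]^m}\in\mathscr T$ for all $g\in\Z^m$. The open faces of a cube include its vertices and its interior.

\begin{prop}\label{tiles}
There are a Euclidean space $E$, a submanifold $\Sigma\subset E$ of codimension $m-n$, a compact set $\Sigma_0\subset\Sigma$ and a finite set $\mathscr T$ of smooth maps $[0,1]^m\to E$ with the following properties.
\begin{enumerate}
\item The restriction of each element of $\mathscr T$ to each open face is transverse to $\Sigma$.
\item For every connected $n$-manifold $W$, there are a map $F$ tiled by $\mathscr T$ and a component $W'$ of $F^{-1}(\Sigma)$, diffeomorphic to $W$, with $F(W')\subset\Sigma_0$.
\end{enumerate}
\end{prop}

\begin{proof}
We average normal projections, as is done in manifold fitting~\cite{FIKLN}. Let $E$ be the space of pairs $(A,v)$, with $A$ a symmetric $m\times m$ matrix and $v\in\R^m$. Let $\mathscr P$ be the set of orthogonal projections of rank $m-n$. If $\dist(A,\mathscr P)<1/4$ in operator norm, let $\Pi(A)\in\mathscr P$ be the spectral projection of $A$ for the eigenvalues greater than $1/2$. Define
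\[\Sigma=\{(A,v):\dist(A,\mathscr P)<1/4,\ \Pi(A)v=0\},\]
and let $\Sigma_0$ be the part where $\dist(A,\mathscr P)\leq1/8$ and $|v|\leq1$.

Fix a small $\delta>0$, put $R_0=\sqrt m+2$, and choose a finite $\delta$-dense set of \emph{labels} in $\mathscr P\times\{|v|\leq R_0\}$. Given labels $(Q_g,v_g)_{g\in\Z^m}$ and $w\in E$, put
\[F(x)=w+\sum_{g\in\Z^m}\Big(\prod_{i=1}^m\chi(x_i-g_i)\Big)\big(Q_g,\ v_g+Q_g(x-g)\big).\]
For fixed $w$, these maps use a finite set $\mathscr T$ of tiles. By Sard's theorem, we can fix $w$ with $|w|\leq\delta$ so that (1) holds.

Embed $W$ as in Lemma~\ref{flat}. If $\dist(g,W)\leq R_0$, let $p_g$ be the point of $W$ nearest to $g$, and choose the label of $g$ within $\delta$ of $(P_{p_g},g-p_g)$. Choose the other labels arbitrarily. Let $p\in W$. The points $g$ that contribute to $F$ on the ball $B(p,2)$ satisfy $|g-p|\leq R_0$, hence $|p_g-p|\leq2R_0$. By~\eqref{reach} and~\eqref{slow},
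\[F(x)=(A(x),v(x))=\big(P_p,\,P_p(x-p)\big)+O(\delta)\qquad\text{in }C^1(B(p,2)).\]
So $P_p$ is injective on the image of $\Pi(A(x))$, and $F(x)\in\Sigma$ if and only if $P_p\Pi(A(x))v(x)=0$. Write $x=p+y$, with $y$ in the closed unit ball of the normal space. The equation takes the form $y+O(\delta)=0$, with an error that is small in $C^1$. It has a unique solution $y(p)$, which is non-degenerate and of size $O(\delta)$. Therefore $F^{-1}(\Sigma)$ meets the closed and the open unit tubes around $W$ in the same set $W'$, the graph of the smooth section $p\mapsto y(p)$. This proves (2).
\end{proof}

\subsection{Stretching}

Fix a smooth $H\colon[0,1]\to[0,1]$ with $H(0)=0$, $H(1)=1$ and $H'>0$ on $(0,1)$, all of whose derivatives vanish at the endpoints. A \emph{staircase} is a continuous surjection $s\colon\R\to\R$ with $s(\Z)\subset\Z$ that, on each interval $[k,k+1]$, is constant or equal to $s(k)+H(\cdot-k)$.

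\begin{lem}\label{stretch}
Let $F$ and $W'$ be as in Proposition~\ref{tiles}, and let $S=s_1\times\dots\times s_m$ be a product of staircases. Then $F\circ S$ is tiled by a finite set of maps transverse to $\Sigma$, which is independent of $F$ and $S$. Moreover, $S^{-1}(W')$ is diffeomorphic to $W'$.
\end{lem}

\begin{proof}
The tiles of $F\circ S$ have the form $\tau\circ(\sigma_1\times\dots\times\sigma_m)$, with $\tau\in\mathscr T$ and $\sigma_i\in\{0,H\}$. At each point, the image of the differential of $\sigma_1\times\dots\times\sigma_m$ is the tangent space to the open face containing the image point. This gives the first assertion.

Let $V_i=(s_1\times\dots\times s_i\times\mathrm{id})^{-1}(W')$. Since $W'$ is transverse to all the faces of the grid, $V_i$ is a manifold, and the integers are regular values of the coordinate $x_{i+1}$ on it. We obtain $V_{i+1}$ by cutting $V_i$ along these levels and inserting cylinders, which does not change the diffeomorphism type. In detail, take a collar $\{(p,r):|r|<\eps(p)\}$ of the level $k$, in which $x_{i+1}=k+r$, with $\eps<1/2$ so small that $\{|r|\leq\eps/2\}$ is closed in $V_i$. Its preimage in $V_{i+1}$ is $\{(p,z):|s_{i+1}(z)-k|<\eps(p)\}$. Where $|s_{i+1}(z)-k|<\eps(p)/2$, modify the map $z\mapsto s_{i+1}(z)-k$, smoothly in $p$, so that its derivative becomes positive. Doing this for all $k$ turns the projection $V_{i+1}\to V_i$ into a diffeomorphism.
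\end{proof}

\section{Realizing manifolds as leaves}\label{secreal}

\subsection{A superposition formula}

We first write $F\circ S$ in terms of curves, for one well-chosen $S$. For $0\leq j\leq m$ and $l\in\Z^m$, consider the open cube
\[C_{j,l}=\prod_{i=1}^m\big(j+(m+1)l_i,\ j+(m+1)(l_i+1)\big).\]
A point has only $m$ coordinates, so for some $j$ none of them is congruent to $j$ modulo $m+1$. Hence the torus $\mathbb T=(\R/(m+1)\Z)^m$ has a partition of unity $\rho_0,\dots,\rho_m$ such that the support of $\rho_j$ lies in the image of $C_{j,0}$. For $F$ tiled by $\mathscr T$, let $F_{j,l}\colon\mathbb T\to E$ be the smooth map whose lift equals $\rho_jF$ on $C_{j,l}$. As $F$, $j$ and $l$ vary, only finitely many maps $F_{j,l}$ occur. Let $E'$ be the vector space that they span.

Choose pairwise distinct powers of two $p_i(k)$, for $1\leq i\leq m$ and $k\in\Z$. The \emph{address} of $l\in\Z^m$ is the integer $a(l)=\sum_ip_i(l_i)$, and it determines $l$. We store $F$ in the curves
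\[\gamma_j^F\colon\R\to E',\qquad\gamma_j^F(z)=\sum_{l\in\Z^m}\chi(z-a(l))F_{j,l}.\]

Next, for each $i$, we define a smooth curve $(s_i,\psi_{i0},\dots,\psi_{im})\colon\R\to\R^{m+2}$. On each interval $[k,k+1]$, it runs along one edge of the lattice $\Z^{m+2}$, with the parametrization $H$. When $s_i$ reaches an integer $j+(m+1)k$, with $0\leq j\leq m$, it pauses while $\psi_{ij}$ moves monotonically from $p_i(k-1)$ to $p_i(k)$. Then $s_i$ advances to the next integer. Thus $s_i$ is a staircase, and the lengths of its pauses tend to infinity in both directions. Put $S=s_1\times\dots\times s_m$.

\begin{lem}\label{superposition}
For every $F$ tiled by $\mathscr T$ and every $x\in\R^m$,
\[F(S(x))=\sum_{j=0}^m\Big[\gamma_j^F\Big(\sum_{i=1}^m\psi_{ij}(x_i)\Big)\Big]\big(S(x)\bmod(m+1)\big).\]
\end{lem}

\begin{proof}
If $S(x)\in C_{j,l}$, then $\psi_{ij}(x_i)=p_i(l_i)$ for all $i$, and the $j$-th term equals $(\rho_jF)(S(x))$. If $S(x)$ lies in no cube of the $j$-th family, then $\rho_j$ and all the $F_{j,l}$ vanish at $S(x)$, so the same equality holds. Now sum over $j$.
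\end{proof}

Let $\gamma_i\colon\R\to\mathbb C^{m+2}$ be the curve whose components have modulus one and arguments $2\pi s_i/(m+1),2\pi\psi_{i0},\dots,2\pi\psi_{im}$. Let $\mathscr C$ be the family of all the curves $\gamma_i$ and $\gamma_j^F$, viewed in $\mathbb C^{m+2}\oplus E'$. It has finitely many letters.

The family $\mathscr C$ is sparse. Indeed, $\gamma_i$ is $1$-periodic during a pause, so its letters change only near the advances of $s_i$. The letters of $\gamma_j^F$ vanish away from the addresses. An address has exactly $m$ binary digits equal to $1$, so an interval of length $2^k$ contains at most $2(k+1)^m$ addresses.

\subsection{Construction of the foliation}

\begin{proof}[Proof of Theorem~\ref{univ}]
Apply Lemma~\ref{reading} to $\mathscr C$, and let $B'\colon Y\to E'$ be the second component of $B$. On the open set $Y^\circ$ where the $m+2$ complex components of $B$ do not vanish, their arguments define smooth maps $\sigma\colon Y^\circ\to\R/(m+1)\Z$ and $\Psi_0,\dots,\Psi_m\colon Y^\circ\to\R/\Z$. Along $\phi_{t(\gamma_i)}$, these are the reductions of $s_i$ and of the $\psi_{ij}$. Define
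\[Z=\Big\{(\xi,\eta)\in(Y^\circ)^m\times Y^{m+1}:\ \mathrm{pr}(\eta_j)=\sum_{i=1}^m\Psi_j(\xi_i)\ \text{ for }0\leq j\leq m\Big\}.\]
This submanifold is transverse to the product foliation of $Y^{2m+1}$. The induced foliation has dimension $m$ and codimension $4m+2$. The suspension flows of the first $m$ factors lift to a smooth frame of its tangent bundle. Define also
\[G\colon Z\to E,\qquad G(\xi,\eta)=\sum_{j=0}^m[B'(\eta_j)]\big(\sigma(\xi_1),\dots,\sigma(\xi_m)\big).\]

For $F$ tiled by $\mathscr T$, consider the map $\Phi_F\colon\R^m\to Z$ given by
\[\xi_i=\phi_{t(\gamma_i)}(x_i),\qquad\eta_j=\phi_{t(\gamma_j^F)}\Big(\sum_i\psi_{ij}(x_i)\Big).\]
It parametrizes a whole leaf of $Z$, and $G\circ\Phi_F=F\circ S$ by Lemma~\ref{superposition}. The word of $\gamma_i$ formed by one pause and the two adjacent advances occurs only finitely many times. So $t(\gamma_i)$ is not periodic and is isolated in its orbit, and $\Phi_F$ is an embedding. All the images $\Phi_F(\R^m)$ lie in one compact subset of $Z\cap Y_0^{2m+1}$, since the complex components of $B(\xi_i)$ have modulus one on them.

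Let $U\subset G^{-1}(\Sigma)$ be the set of points at which the restriction of $G$ to the leaf is transverse to $\Sigma$. It is a submanifold transverse to the foliation of $Z$. It therefore inherits a foliation of dimension $n$ and codimension $4m+2$. Given a connected $n$-manifold $W$, take $F$ and $W'$ from Proposition~\ref{tiles}. By Lemma~\ref{stretch}, $L_W=\Phi_F(S^{-1}(W'))$ is an embedded leaf of $U$ diffeomorphic to $W$. It has no holonomy, because it lies in a simply connected leaf of $Z$.

Let $K$ be the closure in $Z$ of the union of the leaves $L_W$. It is compact. On these leaves, $G$ takes values in $\Sigma_0$. By Lemma~\ref{stretch}, the value of $G$ and its derivatives along the frame then stay in a compact set of $1$-jets transverse to $\Sigma$. Hence $K\subset U$. The set $K$ is saturated, and $h(K)=0$ by Lemma~\ref{entropy}. Proposition~\ref{closing} places $K\times\{\mathrm{pt}\}$ in a closed foliated manifold of codimension $4m+3=8n+11$. The leaves in $K$ and the entropy are unchanged, and the $L_W$ remain embedded and without holonomy.
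\end{proof}

\section{Non-leaves in a given codimension}\label{secnon}

\subsection{Pencils and Steenrod squares}

Let $M$ be a closed topological manifold. Let $\mathscr D$ be the bounded derived category of sheaves of $\kk$-vector spaces on $M$, and let $\mathscr D'$ be that of sheaves of $\kk[\Z/2]$-modules. Tensor products are taken over $\kk$. They are exact, and there are no signs. We allow morphisms of any degree. The ring $H^*(M;\kk)$ acts on them, and composition and tensor product are bilinear for this action.

For an open set $\Omega\subset M$, let $\kk_\Omega$ be the constant sheaf on $\Omega$ extended by zero. Then $\kk_\Omega\otimes\kk_\Omega=\kk_\Omega$, and
\[\Hom^*_{\mathscr D}(\kk_\Omega,\kk_M)=H^*(\Omega;\kk),\qquad\Hom^*_{\mathscr D}(\kk_M,\kk_\Omega)=H_c^*(\Omega;\kk).\]
In $\mathscr D'$, for the trivial actions, these groups are tensored with $H^*(\Z/2;\kk)=\kk[a]$. Here $a$ is the class of the extension
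\begin{equation}\label{ext}0\to\kk\to\kk[\Z/2]\to\kk\to0,\end{equation}
and forgetting the action amounts to setting $a=0$.

For a complex $\mathcal E$, let $\St(\mathcal E)$ be $\mathcal E\otimes\mathcal E$, with the action that exchanges the factors. This operation preserves quasi-isomorphisms. It therefore defines a non-additive functor $\St\colon\mathscr D\to\mathscr D'$, which commutes with tensor products. This is the sheaf-theoretic construction of the Steenrod squares (see Epstein~\cite{Ep}, and Lonergan~\cite{Lo} for the functorial formulation):
\begin{equation}\label{steenrod}\St(\omega)=\sum_{i=0}^ja^{j-i}\Sq^i\omega,\qquad\omega\in H^j_c(\Omega;\F_2).\end{equation}

The next proposition is our obstruction. We write $\iota$ for the generator of $H^q_c(\R^q;\F_2)$, and identify $H^*(N\times\R^q)$ with $H^*(N)$.

\begin{prop}\label{obstruction}
Let $X_i,X_i'\in H^s(M;\kk)$ for $1\leq i\leq d$. There is a non-zero polynomial $D$ on $\kk^d$ with the following property. Let $\lambda\in\kk^d$ satisfy $D(\lambda)\neq0$, and let $\Omega=N\times\R^q$ be an open subset of $M$, where $N$ is a manifold and $q<d$. Let $\omega\in H_c^*(N;\F_2)$ and $y_1,\dots,y_d\in H^*(N;\kk)$ be homogeneous classes such that
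\[(X_i+\lambda_iX_i')\,y_i=0,\qquad1\leq i\leq d.\]
Then the class $\big(X_1'\cdots X_d'\,(y_1\cdots y_d\,\omega)^2\big)\times\iota$ of $H_c^*(\Omega;\kk)$ has zero image in $H^*(M;\kk)$.
\end{prop}

\begin{proof}
Put $g_i=X_i+\lambda_iX_i'$ and $y=y_1\cdots y_d$. Let $z\in H^*(M;\kk)$ be the image of $(y\omega)\times\iota$, that is, the composition
\[\kk_M\xrightarrow{\ \omega\times\iota\ }\kk_\Omega\xrightarrow{\ y\ }\kk_M.\]
We show that $X_1'\cdots X_d'\St(z)$ is divisible by $a^d$, and then look at the coefficient of $a^q$.

\emph{Step 1. Choice of $D$.} Let $\kk_M\to\mathcal I$ be a bounded resolution in which $X_i$ and $X_i'$ are represented by global cocycles $\xi_i$ and $\xi_i'$, for example a truncated Godement resolution. With an indeterminate $T_i$, let $\mathcal E_i$ be the mapping fibre (the cone shifted by $-1$) of
\[\xi_i+T_i\xi_i'\colon\ \kk_M\otimes\kk[T_i]\longrightarrow\mathcal I[s]\otimes\kk[T_i].\]
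The complex $\mathcal E=\mathcal E_1\otimes\dots\otimes\mathcal E_d$ is a complex of modules over $R=\kk[T_1,\dots,T_d]$. It has a finite filtration whose quotients are quasi-isomorphic to shifts of the constant sheaf $R$. As $M$ is a closed manifold, $H^*(M;\mathcal E)$ is a finitely generated $R$-module. Choose $D\neq0$ such that $H^*(M;\mathcal E)[1/D]$ is free over $R[1/D]$.

Let $\mathcal E^{(i)}=\mathcal E/(T_1-\lambda_1,\dots,T_i-\lambda_i)$. Multiplication by $T_i-\lambda_i$ gives exact sequences
\[0\to\mathcal E^{(i-1)}\to\mathcal E^{(i-1)}\to\mathcal E^{(i)}\to0.\]
Suppose that $D(\lambda)\neq0$. By freeness and induction on $i$, after inverting $D$ the first arrow is injective in cohomology, and $H^*(M;\mathcal E^{(i)})$ is the corresponding quotient of $H^*(M;\mathcal E)$. Since $D$ acts on $\mathcal E^{(d)}$ as a non-zero scalar,
\begin{equation}\label{onto}H^*(M;\mathcal E)\to H^*(M;\mathcal E^{(d)})\quad\text{is surjective.}\end{equation}

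\emph{Step 2. Lifting $z$.} The complex $\mathcal E^{(d)}$ is the tensor product of the mapping fibres of the $g_i$. Since $g_iy_i=0$, the morphism $y_i\colon\kk_\Omega\to\kk_M$ lifts to the mapping fibre of $g_i$. Take the tensor product of these lifts and precompose it with $\omega\times\iota$. This lifts $z$ to $H^*(M;\mathcal E^{(d)})$. By~\eqref{onto}, there is $\tilde z\colon\kk_M\to\mathcal E$ such that
\begin{equation}\label{lift}z=(p_1\otimes\dots\otimes p_d)\circ\tilde z,\end{equation}
where $p_i\colon\mathcal E_i\to\kk_M$ is the projection to $\kk_M\otimes\kk[T_i]$ followed by evaluation at $\lambda_i$.

\emph{Step 3. Each pencil gives a factor $a$.} Let $p_i'\colon\mathcal E_i\to\kk_M$ be the same projection followed by the derivative at $\lambda_i$. In $\mathscr D$, the projection is annihilated by $X_i+T_iX_i'$. Evaluating and differentiating this relation at $\lambda_i$, we obtain
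\[g_ip_i=0,\qquad X_i'p_i=g_ip_i'.\]
Consequently,
\[X_i'(p_i\otimes p_i)=(g_ip_i')\otimes p_i=p_i'\otimes(g_ip_i)=0.\]
So the morphism $X_i'\St(p_i)\colon\St(\mathcal E_i)\to\kk_M$ vanishes when the action is forgotten. By adjunction, its composition with $\kk_M\to\kk_M[\Z/2]$ vanishes in $\mathscr D'$. The exact triangle of~\eqref{ext} then gives $X_i'\St(p_i)=a\varphi_i$ for some morphism $\varphi_i$ of $\mathscr D'$. Applying $\St$ to~\eqref{lift}, we get
\begin{equation}\label{divisible}X_1'\cdots X_d'\St(z)=a^d\,(\varphi_1\otimes\dots\otimes\varphi_d)\circ\St(\tilde z)\ \in\ a^dH^*(M;\kk)[a].\end{equation}

\emph{Step 4. The coefficient of $a^q$.} We have $\St(y)\equiv y^2$ modulo $a$. Since $\Sq^i(\omega\times\iota)=\Sq^i\omega\times\iota$, formula~\eqref{steenrod} gives $\St(\omega\times\iota)\equiv a^q(\omega^2\times\iota)$ modulo $a^{q+1}$. Hence the coefficient of $a^q$ in $\St(z)$ is the image of $(y\omega)^2\times\iota$. As $q<d$, the conclusion follows from~\eqref{divisible}.
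\end{proof}

\subsection{A family of three-manifolds}

We now produce pencils with arbitrary eigenvalues in a fixed dimension.

\begin{lem}\label{three}
For every $\lambda\in\kk\setminus\F_2$, there are a closed connected $3$-manifold $V_\lambda$ and classes $x,x'\in H^1(V_\lambda;\F_2)$ and $y\in H^1(V_\lambda;\kk)$ such that
\[(x+\lambda x')y=0,\qquad x'y^2\neq0.\]
\end{lem}

\begin{proof}
Let $\F=\F_2(\lambda)$, a field of degree $f\geq2$, and consider the additive group $\Gamma=\F_2^2\times\F$. Let $x,x'$ be the first two coordinates. For $i\in\Z/f$, let $y_i\in\Hom(\Gamma,\kk)$ be the projection to $\F$ followed by $c\mapsto c^{2^i}$, and put $\lambda_i=\lambda^{2^i}$. Then $H^*(\Gamma;\kk)=\kk[x,x',y_0,\dots,y_{f-1}]$. Extend $\Sq^1$ linearly over $\kk$. Writing $y_i$ in a basis defined over $\F_2$ shows that $\Sq^1y_i=y_{i-1}^2$.

Put $\kappa_i=(x+\lambda_ix')y_i$. The class $\kappa_0\in H^2(\Gamma;\F)$ defines a central extension $\widetilde\Gamma$ of $\Gamma$ by $\F$, on which $\kappa_0$ vanishes. In the Hochschild--Serre spectral sequence with coefficients in $\kk$, the degree one generators of the fibre transgress to the $\kappa_i$. These are linearly independent, so the kernel of $d_2$ on $E_2^{0,2}$ is spanned by the squares of the generators. The squares transgress to the classes
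\[\Sq^1\kappa_i=(x^2+\lambda_ix'^2)y_i+(x+\lambda_ix')y_{i-1}^2.\]
Thus the kernel of $H^3(\Gamma;\kk)\to H^3(\widetilde\Gamma;\kk)$ is spanned by the $\Sq^1\kappa_i$ and by the products of the $\kappa_i$ with linear forms.

Put $c=(\lambda_0+\lambda_1)/(\lambda_1^2+\lambda_1)$. Define a linear form $\epsilon$ on $H^3(\Gamma;\kk)$ by
\[\epsilon(x^jx'^{1-j}y_0^2)=\lambda_0^j\quad(j=0,1),\qquad\epsilon(x^jx'^{2-j}y_1)=c\lambda_1^j\quad(j=0,1,2),\]
and $\epsilon=0$ on the other monomials. It vanishes on the multiples of the $\kappa_i$, and on $\Sq^1\kappa_i$ for $i\neq1$. Also $\epsilon(\Sq^1\kappa_1)=c(\lambda_1^2+\lambda_1)+\lambda_0+\lambda_1=0$. Since $\epsilon(x'y_0^2)=1$, the class $x'y_0^2$ is non-zero on $\widetilde\Gamma$.

By Thom~\cite{Tm}, every homology class with coefficients in $\F_2$ is the image of the fundamental class of a closed manifold. So there is a map from a closed connected $3$-manifold to $B\widetilde\Gamma$ under which $x'y_0^2$ has a non-zero pull-back. Take for $y$ the pull-back of $y_0$.
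\end{proof}

\subsection{Turning classes into characteristic classes}\label{subchar}

The classes $x,x'$ have no reason to extend to the ambient manifold. We force suitable multiples of them to do so.

Fix $b\geq3$. Put $\mu_i=2^{b+i-1}+2^{4b+2}$ and $A=\prod_{i=1}^b\R\mathrm P^{\mu_i}$, and let $t_1,\dots,t_b$ be the generators of $H^1(A;\F_2)$. Let $\mathscr L$ be the set of non-zero linear forms in the $t_i$, and let $\mathscr L'=\mathscr L\setminus\{t_1,\dots,t_b\}$. Define
\[r=|\mathscr L'|=2^b-1-b,\qquad Q=2^{2b+1},\qquad\theta=\prod_{\alpha\in\mathscr L}\alpha^Q.\]
Let $V$ be a product of closed connected manifolds of dimension at most $3$, with classes $x_\alpha\in H^1(V;\F_2)$ for $\alpha\in\mathscr L'$. Put $\ell_\alpha=\alpha+x_\alpha$ for $\alpha\in\mathscr L'$, and $\ell_{t_i}=t_i$. Let $N$ be the total space of the sum of the $r$ real line bundles on $V\times A$ with classes $\ell_\alpha$, $\alpha\in\mathscr L'$. The Euler class modulo two of this bundle is $e=\prod_{\alpha\in\mathscr L'}\ell_\alpha$.

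Call a class of $N$ \emph{characteristic} if it is given by a polynomial in the Stiefel--Whitney classes of $N$ that depends neither on $V$ nor on the $x_\alpha$.

\begin{lem}\label{char}
The classes $\theta x_\alpha$, for $\alpha\in\mathscr L'$, and the class $\theta^re$ are characteristic.
\end{lem}

\begin{proof}
The total Stiefel--Whitney class is
\begin{equation}\label{sw}w(N)=w(V)\prod_{\alpha\in\mathscr L}(1+\ell_\alpha)\prod_{i=1}^b\big(1+t_i^{2^{b+i-1}}\big)\big(1+t_i^{2^{4b+2}}\big).\end{equation}
Let $J$ be the ideal generated by the classes of positive degree of the factors of $V$. The fourth power of any element of $J$ is zero. Modulo $J$, the product over $\mathscr L$ has degree less than $2^b$, so it equals $w'=\sum_{j<2^b}w_j(N)$. Hence the component of degree $2^{b+i-1}$ of $w(N)/w'$ is $t_i^{2^{b+i-1}}$ modulo $J$. Raise it to the power $2^{b+2-i}\geq4$. We find that $t_i^Q$ is characteristic, and so is $\alpha^Q=\ell_\alpha^Q$ for every $\alpha\in\mathscr L$.

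Let $\sigma_j$ be the $j$-th Newton polynomial in the Stiefel--Whitney classes. It is additive under direct sums, and equals $w_1^j$ on a line bundle. For $j\geq4$, it vanishes on $TV$. Since the $\mu_i$ are even,
\[\sigma_{1+kQ}(N)=\sum_{\alpha\in\mathscr L}\ell_\alpha\,(\alpha^Q)^k,\qquad k\geq1.\]
For $\beta\in\mathscr L$, consider the polynomial $L_\beta(T)=\prod(T+\gamma^Q)$, where $\gamma$ runs over $(\mathscr L\cup\{0\})\setminus\{\beta\}$. Its coefficients are characteristic and its constant term is zero. Therefore $\sum_\alpha\ell_\alpha L_\beta(\alpha^Q)=\theta\ell_\beta$ is characteristic. Finally, $\theta x_\alpha$ is the sum of $\theta\ell_\alpha$ and some of the $\theta t_i$, while $\theta^re=\prod_{\alpha\in\mathscr L'}\theta\ell_\alpha$.
\end{proof}

\subsection{Construction of the non-leaves}

\begin{proof}[Proof of Theorem~\ref{nonleaf}]
Put $d=q+2$, and let $b$ be the least integer with $2^b\geq4(d+1)$. With the notations of Subsection~\ref{subchar}, we have $r\geq2^{b-1}\geq2d+1$, and
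\[n_0:=3d+\dim A+r\leq Cq^4\log(q+1).\]
Let $n\geq n_0$, and write $n=n_0+2j+\eps$ with $\eps\in\{0,1\}$.

For $\lambda\in(\kk\setminus\F_2)^d$, let
\[V=V_{\lambda_1}\times\dots\times V_{\lambda_d}\times(\R\mathrm P^2)^j,\]
and let $x_i,x_i',y_i$ be the classes given by Lemma~\ref{three} on the $i$-th factor. Take $x_1,x_1',\dots,x_d,x_d'$ as $2d$ of the classes $x_\alpha$, with indices independent of $\lambda$. Choose the remaining ones so that $\sum_\alpha x_\alpha=w_1(V)$. Let $N_\lambda$ be the resulting total space. The sum of the elements of $\mathscr L$ is zero, so~\eqref{sw} shows that $N_\lambda$ is orientable.

The $n$-manifold $N_\lambda\times\R^\eps$ is the interior of a compact orientable disc bundle, whose fundamental group is generated by loops in the boundary. Attach $2$-handles along finitely many such loops to kill this group, and take the double. We get a closed simply connected $n$-manifold containing the disc bundle. Let $W$ be the connected sum along a ray of these countably many manifolds, formed away from the disc bundles. Then $W$ is open and simply connected, and it contains each $N_\lambda\times\R^\eps$ as a relatively compact open set.

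Suppose that $W$ is homeomorphic to a leaf of a $C^0$ foliation of codimension $q'\leq q$ of a closed topological manifold $M$. By Lemma~\ref{reeb}, each $N_\lambda\times\R^{q'+\eps}$ is homeomorphic to an open subset of $M$, and $q'+\eps<d$. Stiefel--Whitney classes are defined for topological manifolds. They are natural under open embeddings and unchanged by a product with $\R$. Evaluate the polynomials of Lemma~\ref{char} on those of $M$. This gives homogeneous classes $X_i,X_i',P$ of $M$, \emph{independent of $\lambda$}, whose restrictions to every $N_\lambda$ are
\[X_i=\theta x_i,\qquad X_i'=\theta x_i',\qquad P=\theta^re.\]
Let $D$ be the polynomial given by Proposition~\ref{obstruction}. Since $\kk\setminus\F_2$ is infinite, we can fix $\lambda\in(\kk\setminus\F_2)^d$ with $D(\lambda)\neq0$. On $N_\lambda$, we have $(X_i+\lambda_iX_i')y_i=0$.

It remains to choose $\omega$. Put $\bar e=\prod_{\alpha\in\mathscr L'}\alpha$. Then $\theta^{r+d}\bar e^2=\rho^2$, where $\rho\in\F_2[t_1,\dots,t_b]$ is a non-zero homogeneous polynomial of degree
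\[(2^b-1)2^{2b}(r+d)+r\leq2^{4b+1}\leq\mu_i/2.\]
Pick a monomial $\prod t_i^{k_i}$ of $\rho$ and put $u=\prod t_i^{\mu_i/2-k_i}$. Then $\rho^2u^2$ is the top class of $A$, because each of its other monomials has an exponent greater than the corresponding $\mu_i$. Let $v$ be the product of the degree one generators of the factors $\R\mathrm P^2$. Let $\tau\in H_c^r(N_\lambda;\F_2)$ be the Thom class, so that $\tau^2=e\tau$. For $\omega=uv\tau$, we get
\[P\,X_1'\cdots X_d'\,(y_1\cdots y_d\,\omega)^2=\Big(v^2\prod_{i=1}^dx_i'y_i^2\Big)\,\theta^{r+d}e^2u^2\,\tau.\]
The first factor on the right is a non-zero class of top degree on $V$. It annihilates the $x_\alpha$, so we may replace $e$ by $\bar e$. The product is therefore a non-zero class of top degree in $H_c^*(N_\lambda;\kk)$. As $N_\lambda$ is connected, the product of this class with $\iota$ has a non-zero image in the top cohomology of $M$. But $P$ is defined on $M$, so Proposition~\ref{obstruction} says that this image is zero. This contradiction completes the proof.
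\end{proof}

Theorem~\ref{main} follows. The upper bound is Theorem~\ref{univ}, and Theorem~\ref{nonleaf} gives $q(n)>q$ whenever $Cq^4\log(q+1)\leq n$.

\end{document}
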